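\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Col}{Col}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title[The tree property and saturated ideals]{The tree property and saturated ideals at double successor cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From a huge cardinal we obtain a model in which $\aleph_2$ has the tree property and carries a normal $\aleph_3$-saturated ideal. This settles a problem of Cox and Eskew. The result extends to the double successor of any regular cardinal, and to the double successor of a singular strong limit cardinal of any prescribed cofinality.
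\end{abstract}

\maketitle

\section{Introduction}

A small cardinal can resemble a large one by satisfying a compactness principle, or by being the critical point of a generic elementary embedding. The basic property of the first kind is the tree property $TP(\kappa)$: every tree of height $\kappa$ with levels of size less than $\kappa$ has a cofinal branch. Mitchell and Silver \cite{Mi} obtained it at $\aleph_2$. Cummings and Foreman \cite{CF} obtained it at the double successor of a singular strong limit cardinal of countable cofinality, and Golshani and Mohammadpour \cite{GM} did so for every cofinality. The basic properties of the second kind are the existence of a saturated ideal and Chang's conjecture. Kunen's method \cite{Ku} produces both at the successor of any regular cardinal, starting from a huge cardinal; see \cite{Fo}.

Cox and Eskew \cite{CE} took up the problem of whether a successor cardinal, and in particular $\aleph_2$, can have the tree property and carry a saturated ideal. They proved that if $\nu$ is regular, $2^{<\nu}\le\nu^+$, and $\nu^+$ carries a saturated ideal, then $\square^*_\nu$ holds, so that $TP(\nu^+)$ fails. They also found obstacles to the usual lifting arguments when $2^{<\nu}$ is larger, and Eskew \cite{Es} found an obstacle to the use of side conditions. To our knowledge the problem has remained open at every successor cardinal. We give a positive solution.

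\begin{theorem}[Main theorem]\label{main}
Let $\mu$ be an infinite regular cardinal with a huge cardinal above it. Some generic extension, with no new sequences of ordinals of length less than $\mu$, satisfies:
\begin{enumerate}
\item $2^\mu=2^{\mu^{++}}=\mu^{+3}$.
\item There is a normal $\mu^{+3}$-saturated ideal on $\mu^{++}$.
\item $(\mu^{+3},\mu^{++})\twoheadrightarrow(\mu^{++},\mu^+)$.
\item $TP(\mu^{++})$ and $TP(\mu^{+3})$.
\end{enumerate}
\end{theorem}

Thus the assumption $2^{<\nu}\le\nu^+$ cannot be dropped from the theorem of Cox and Eskew. By that theorem, our value of $2^\mu$ is the least possible. We also treat singular $\mu$.

\begin{theorem}\label{sing}
Let $\mu$ be supercompact with a huge cardinal above it, and let $\delta<\mu$ be an infinite regular cardinal. In some generic extension, $\mu$ is a strong limit cardinal of cofinality $\delta$, $2^\mu=\mu^{+3}$, $TP(\mu^{++})$ holds, and so do items (2) and (3) above.
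\end{theorem}

The idea we take from \cite{GM}, which descends from \cite{Mi,Ab,CF}, is to compute each collapsing coordinate in an intermediate model, chosen so that the elementary embedding reproduces the whole system of models. The forcing is then analyzed as a projection of the product of a poset with a chain condition and a closed poset. We combine this with Kunen's universal collapse, and make two changes.

First, the intermediate models do not form a chain. They are indexed by elementary submodels, of the kind introduced by Magidor \cite{Ma71} and used as side conditions in \cite{MV}. This lets the image of the lower collapse absorb the upper collapse, although the embedding moves the Cohen coordinates on which the latter depends. Second, the Cohen part is an Easton product below a Mahlo cardinal $\theta$, which becomes $\mu^+$. One Cohen condition can then prescribe a bit on each of fewer than $\theta$ coordinates. This is what makes Mitchell's branch argument work for models that are not nested.

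Section 2 develops Mitchell forcing over a family of sets, and Section 3 introduces the family we use. In Section 4 we define the model and prove items (1)--(3) of Theorem \ref{main}. Item (4) is proved in Section 5, and Theorem \ref{sing} in Section 6.

\section{Frames and Mitchell Forcing}

Fix a regular $\mu$ and a Mahlo cardinal $\theta>\mu$. Let $\rho<\theta$ be the least inaccessible cardinal above $\mu$. A poset is $\nu$-closed if decreasing sequences of length less than $\nu$ have lower bounds. We use Easton's lemma in the following form.

\begin{lemma}[Easton's lemma]
Let $\nu$ be regular and uncountable, let $\PP$ be $\nu$-c.c., and let $\UU$ be $\nu$-closed.
\begin{enumerate}
\item If $D\subseteq\PP\times\UU$ is dense open, then for densely many $u$ the set $\{p:(p,u)\in D\}$ is dense.
\item Sequences in $V^{\PP\times\UU}$ of fewer than $\nu$ elements of $V$ belong to $V^\PP$.
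\item $\PP$ is $\nu$-c.c.\ in $V^\UU$.
\end{enumerate}
\end{lemma}

Given a name $\dot b$, two conditions \emph{disagree about} $\beta$ if one forces $\beta\in\dot b$ and the other forces $\beta\notin\dot b$. A projection $\pi$ is \emph{exact} if whenever $t\le\pi(s)$ there is $s'\le s$ with $\pi(s')=t$.

\begin{lemma}\label{split}
Let $\pi:\Sb\to\Sb_0$ be an exact projection. If $s$ forces that $\dot b$ is a set of ordinals outside $V^{\Sb_0}$, then there are $s^0,s^1\le s$ with $\pi(s^0)=\pi(s^1)$ which disagree about some ordinal.
\end{lemma}
\begin{proof}
Suppose not. Let $G\ni s$ be generic, with projection $G_0$. Then $\beta\in\dot b^G$ if and only if some $s'\le s$ with $\pi(s')\in G_0$ forces $\beta\in\dot b$. Indeed, suppose such an $s'$ exists and some $s''\le s$ in $G$ forces $\beta\notin\dot b$. Take $t\le\pi(s'),\pi(s'')$ and apply exactness to $s'$ and $s''$ to get a contradiction. So $\dot b^G\in V[G_0]$, contrary to the choice of $s$.
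\end{proof}

\begin{definition}
For a set $Z$, let $\mathbb C(Z)$ consist of the partial functions $p:\theta\times Z\to2$ such that
\[
|\dom(p)\cap(\eta\times Z)|<\eta\quad\text{for every inaccessible }\eta\in(\mu,\theta],
\]
ordered by reverse inclusion. Let $\PP(Z)=\Col(\mu,{<}\theta)\times\mathbb C(Z)$.
\end{definition}

We regard a condition in $\PP(Z)$ as a single partial function. For $Z_0\subseteq Z$, its restriction $p\res Z_0\in\PP(Z_0)$ retains the whole $\Col(\mu,{<}\theta)$ part. The generic function at $z\in Z$ is denoted $c_z:\theta\to2$. By density, the functions $c_z\res\rho$ are pairwise distinct and their proper initial segments lie in $V$.

\begin{lemma}\label{cohen}\
\begin{enumerate}
\item Let $p\in\PP(Z)$ and $A\in[Z]^{<\theta}$. For all sufficiently large $\nu<\theta$, the union of $p$ with any function $\{\nu\}\times A\to2$ is a condition.
\item Let $\chi$ be large and regular. Any element of $H_\chi$ belongs to some $Y\prec H_\chi$ with $\mu,\theta,Z\in Y$ such that $\eta=Y\cap\theta=|Y|<\theta$ is inaccessible and ${}^{<\eta}Y\subseteq Y$.
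\item For such $Y$ and any $p\in\PP(Z)$, we have $p\cap Y\in Y$. Moreover, $p\cup q$ is a condition for every $q\le p\cap Y$ in $Y$.
\item $\PP(Z)$ is $\mu$-directed closed and $\theta$-c.c., and forces $\theta=\mu^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $\nu\ge|A|$ above all first coordinates occurring in $p$. For (2), build a continuous elementary chain of length $\theta$ of models of size less than $\theta$, putting all subsets of each model into the next, and use that $\theta$ is Mahlo.

For (3), the Cohen part of $p\cap Y$ has domain included in $\eta\times Z$. So $|p\cap Y|<\eta$ and $p\cap Y\in Y$. A condition in $Y$ is a subset of $Y$, which gives the second assertion.

By (3), a maximal antichain belonging to $Y$ is included in $Y$. This proves the chain condition, and the rest of (4) is clear.
\end{proof}

\begin{definition}[Frame]
A frame $(Z,I)$ is a set $Z$ and a family $I\subseteq P(Z)$, together with a regular cardinal $\alpha_N>\theta$ for each $N\in I$. Put
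\[
I_N=\{N'\in I:N'\subseteq N\text{ and }\alpha_{N'}<\alpha_N\}.
\]
A subframe is a pair $(Z_0,I_0)$ with $Z_0\subseteq Z$ and $I_0\subseteq I\cap P(Z_0)$ such that $I_N\subseteq I_0$ for all $N\in I_0$. A strand is a set $C\subseteq I$, well-ordered by inclusion, on which $\alpha_N$ has a constant value $\alpha$, and such that $|C|\le\alpha$.
\end{definition}

Both $(N,I_N)$ and $(Z_0,I\cap P(Z_0))$ are subframes. The next definition is by recursion on the values $\alpha_N$, where $\RR_N$ stands for $\RR(N,I_N)$.

\begin{definition}\
\begin{enumerate}
\item[(a)] For $\gamma<\alpha_N$, an $N$-term of height at most $\gamma$ is a subset of $(\gamma\times2)\times\RR_N$ which, read as an $\RR_N$-name for a subset of $\gamma\times2$, is forced to be a function from an ordinal to $2$.
\item[(b)] For $J\subseteq I$, let $\UU(J)$ consist of the functions $r$ such that:
\begin{enumerate}
\item[(1)] $\dom(r)\subseteq J$ is a union of fewer than $\theta$ strands;
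\item[(2)] each $r(N)$ is an $N$-term;
\item[(3)] for each $\alpha$, the heights of the terms $r(N)$ with $\alpha_N=\alpha$ are bounded below $\alpha$.
\end{enumerate}
Put $r'\le^*r$ if $\dom(r)\subseteq\dom(r')$ and $\Vdash_{\RR_N}r(N)\subseteq r'(N)$ for all $N\in\dom(r)$.
\item[(c)] $\RR(Z,I)$ consists of the pairs $(p,r)\in\PP(Z)\times\UU(I)$. Write $(p,r)\res N$ for $(p\res N,r\res I_N)\in\RR_N$. Put $(p',r')\le(p,r)$ if $p'\le p$, $\dom(r)\subseteq\dom(r')$, and
\[
(p',r')\res N\Vdash_{\RR_N}r(N)\subseteq r'(N)\quad\text{for all }N\in\dom(r).
\]
\end{enumerate}
\end{definition}

Any $\RR_N$-name for a binary sequence of length at most $\gamma<\alpha_N$ is equivalent to a term of height at most $\gamma$. We read $r(N)$ as the empty sequence when $N\notin\dom(r)$. The generic sequence added at $N$ is denoted $h_N:\alpha_N\to2$.

\begin{lemma}
If $(Z_0,I_0)$ is a subframe, then $\RR(Z_0,I_0)$ is a complete suborder of $\RR(Z,I)$, and $(p,r)\mapsto(p\res Z_0,r\res I_0)$ is an exact projection.
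\end{lemma}
\begin{proof}
The requirement on the order at $N\in I_0$ involves only coordinates in the subframe. So if $t$ extends the restriction of $s$, the condition which agrees with $t$ on the subframe and with $s$ elsewhere extends both $t$ and $s$.
\end{proof}

Suppose $\dom(r)\subseteq\dom(r')$. Define $r'\triangleright r$ from $r'$ by replacing $r'(N)$, for $N\in\dom(r)$, with a term for ``$r'(N)$ if it extends $r(N)$, and $r(N)$ otherwise''.

\begin{lemma}\label{terms}\
\begin{enumerate}
\item $(\UU(J),\le^*)$ is $\theta$-closed.
\item $r'\triangleright r\le^*r$, and if $(p,r')\le(p,r)$ then $(p,r'\triangleright r)\le(p,r')$.
\item The identity is a projection from the product $\PP(Z)\times\UU(I)$ onto $\RR(Z,I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take coordinatewise unions. The requirements on domains and heights persist because $\theta$ and the $\alpha_N$ are regular. The first part of (2) is immediate. For the second, induction on $\alpha_N$ shows that $(p,r'\triangleright r)\res N$ extends $(p,r')\res N$, and hence forces $(r'\triangleright r)(N)=r'(N)$. Item (3) follows from (2).
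\end{proof}

Together with Easton's lemma, this gives the following.

\begin{corollary}\label{cover}
Every sequence in $V^{\RR(Z,I)}$ of fewer than $\theta$ elements of $V$ belongs to $V^{\PP(Z)}$, and its range is covered by a set in $V$ of size less than $\theta$.
\end{corollary}

The main fact about frames is an approximation property, in the sense of Hamkins \cite{Ha}. Its proof extends Mitchell's argument \cite{Mi} to an arbitrary set of Cohen coordinates.

\begin{theorem}[Approximation theorem]\label{approx}
Let $Z_0\subseteq Z$ and $I_0=I\cap P(Z_0)$. Let $G$ be $\RR(Z,I)$-generic, and let $G_0=G\cap\RR(Z_0,I_0)$. Suppose $b\in V[G]$ is a set of ordinals, and $b\cap x\in V[G_0]$ for every $x\in V$ of size less than $\theta$. Then $b\in V[G_0]$.
\end{theorem}
\begin{proof}
Suppose that $(\bar p,\bar r)$ forces $\dot b$ to be a counterexample.

\begin{claim}
If $p\le\bar p$ and $r\le^*\bar r$, then there are $r'\le^*r$ and $p^0,p^1\le p$ such that $p^0\res Z_0=p^1\res Z_0$, and $(p^0,r')$ and $(p^1,r')$ disagree about some ordinal.
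\end{claim}
\begin{proof}
By Lemma \ref{split}, find $(q^0,r^0),(q^1,r^1)\le(p,r)$ which have the same restriction to $(Z_0,I_0)$ and disagree about some ordinal. The set
\[
J=(\dom(r^0)\cup\dom(r^1))\setminus I_0
\]
is a union of fewer than $\theta$ nonempty strands. The least member of each of them has a point outside $Z_0$, and this point belongs to every member of that strand. Hence there is $A\subseteq Z\setminus Z_0$ of size less than $\theta$ which meets every $N\in J$. Fix $z_N\in A\cap N$.

Let $\nu$ be as in Lemma \ref{cohen}(1) for $A$ and both $q^0,q^1$. For $k<2$, let $p^k$ extend $q^k$ by the constant value $k$ on $\{\nu\}\times A$. Then $p^0\res Z_0=p^1\res Z_0$.

Let $r''$ agree with $r^0$ and $r^1$ on $I_0$. For $N\in J$, let $r''(N)$ be a term for ``$r^k(N)$, where $k=c_{z_N}(\nu)$''. This is an $N$-term because $z_N\in N$. Since $p^k\res N$ forces $r''(N)=r^k(N)$, we have $(p^k,r'')\le(q^k,r^k)$. By Lemma \ref{terms}(2), $r'=r''\triangleright r$ is as required.
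\end{proof}

Take $Y$ and $\eta$ as in Lemma \ref{cohen}(2), with the frame, $\bar p$, $\bar r$ and $\dot b$ in $Y$. List the extensions of $\bar p$ in $Y$ as $\langle p_i:i<\eta\rangle$. Build a $\le^*$-decreasing sequence $\langle r_i:i\le\eta\rangle$, starting with $\bar r$ and taking unions at limits. At step $i$, apply the claim inside $Y$ to $(p_i,r_i)$. This gives $r_{i+1}$, $p_i^0$, $p_i^1$ and an ordinal $\beta_i$ of disagreement, all in $Y$. The closure of $Y$ ensures that $r_i\in Y$ for all $i<\eta$.

Let $x=\{\beta_i:i<\eta\}$. There are $(p,r)\le(\bar p,r_\eta)$ and an $\RR(Z_0,I_0)$-name $\dot y$ such that $(p,r)\Vdash\dot b\cap x=\dot y$. By Lemma \ref{cohen}(3), $p\cap Y=p_i$ for some $i$, and both $(p\cup p_i^0,r)$ and $(p\cup p_i^1,r)$ are conditions. They decide ``$\beta_i\in\dot y$'' in opposite ways. This is impossible, since they have the same restriction to $(Z_0,I_0)$.
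\end{proof}

\section{Preparation}

Let $\kappa$ be the least huge cardinal above $\mu$. Fix $j:V\to M$ with critical point $\kappa$, $j(\kappa)=\lambda$ and ${}^\lambda M\subseteq M$. Then $\lambda$ is measurable, and $M$ contains $j\res V_\lambda$ and its range
\[
X=j[V_\lambda].
\]
From now on $\theta$ is a Mahlo cardinal between $\mu$ and $\kappa$.

\begin{definition}
Let $K$ be the set of all $N$ such that:
\begin{enumerate}
\item $\kappa\in N\prec V_{\xi+\omega}$ for some limit ordinal $\xi\in[\kappa,\lambda)$;
\item $\alpha_N=N\cap\kappa$ is an ordinal greater than $\theta$;
\item the transitive collapse of $N$ is of the form $V_\zeta$.
\end{enumerate}
Let $K^-=\{N\in K:\alpha_N<\kappa\}$, let $L=\{V_{\xi+\omega}:\xi\in[\kappa,\lambda)\text{ is a limit}\}$, and let $E=K\setminus(K^-\cup L)$.
\end{definition}

The collapse sends $\kappa$ to $\alpha_N$, so $\alpha_N$ is inaccessible. Thus $(V_\lambda,K)$ is a frame, with subframes $(V_\lambda,K^-)$ and $(V_\lambda,K^-\cup L)$. Every member of $L\cup E$ includes $\kappa$. In (1) we have $\xi\in N$, since $\xi$ is the largest limit ordinal of $V_{\xi+\omega}$.

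\begin{lemma}\label{small}
If $N\in K^-$, then $|N|<\kappa$.
\end{lemma}
\begin{proof}
Let $k:V_\zeta\to V_{\xi+\omega}$ be the inverse of the collapse. Its critical point is $\alpha_N$, and $k(\alpha_N)=\kappa$. The ordinal $\zeta$ has the form $\bar\xi+\omega$, so if $|N|\ge\kappa$ then $\zeta\ge\kappa+\omega$. In that case
\[
\{B\subseteq P(\kappa):k[\kappa]\in k(B)\}
\]
is a normal fine $\alpha_N$-complete ultrafilter concentrating on sets of order type $\alpha_N$. Then $\alpha_N$ is huge, contrary to the choice of $\kappa$.
\end{proof}

\begin{lemma}\label{trace}
The map $N\mapsto j[N]$ is a bijection from $K$ onto $j(K^-)\cap P(X)$. It preserves inclusion and the values $\alpha_N$.
\end{lemma}
\begin{proof}
Let $N\subseteq V_{\xi+\omega}$, where $\xi<\lambda$. Then $j[N]\in M$ is isomorphic to $N$, and $N\prec V_{\xi+\omega}$ if and only if $j[N]\prec j(V_{\xi+\omega})$. Moreover, $\kappa\in N$ if and only if $\lambda\in j[N]$, and $j[N]\cap\lambda=N\cap\kappa$. As $V_\lambda^M=V_\lambda$, it follows that $N\in K$ if and only if $j[N]\in j(K^-)$.

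If $N'\in j(K^-)$ is included in $X$, then its largest limit ordinal is $j(\xi)$ for some $\xi<\lambda$. So $N'=j[N]$ for some $N\subseteq V_{\xi+\omega}$.
\end{proof}

In particular some member of $j(K^-)$ has value $\kappa$. By elementarity, the set $\{\alpha_N:N\in K^-\}$ is unbounded in $\kappa$.

\section{Main Forcing Notion}

\begin{definition}[Main forcing]
Let $\RR=\RR(V_\lambda,K^-\cup L)$. We also put
\[
\PP=\PP(V_\lambda),\qquad\RR^-=\RR(V_\lambda,K^-),\qquad\RR^*=\RR(V_\lambda,K).
\]
\end{definition}

Each of $\PP,\RR^-,\RR,\RR^*$ is a complete suborder of the next. By Lemma \ref{small} and induction on $\alpha_N$, for $N\in K^-$ the poset $\RR_N$ and the set of $N$-terms have size less than $\kappa$. For every $N\in K$ they have size less than $\lambda$, and $\RR^*\subseteq V_\lambda$.

In this section we also write conditions of $\RR$ as pairs $(s,u)$, with $s\in\RR^-$ and $u\in\UU(L)$. Any subset of $L$ of size at most $\kappa$ is a strand, so $\UU(L)$ is $\kappa$-closed. By Lemma \ref{terms}(2), $\RR$ is a projection of $\RR^-\times\UU(L)$.

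\begin{lemma}\label{card}\
\begin{enumerate}
\item $\RR^-$ is $\kappa$-c.c., and $\RR$ is $\lambda$-c.c.
\item Sequences of ordinals of length less than $\kappa$ in $V^\RR$ belong to $V^{\RR^-}$.
\item $\RR$ adds no sequences of ordinals of length less than $\mu$. It forces $\theta=\mu^+$, $\kappa=\mu^{++}$ and $2^\mu=2^\kappa=\lambda=\mu^{+3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\langle(p_\gamma,r_\gamma):\gamma<\kappa\rangle$ be conditions in $\RR^-$, and put $J_\gamma=\bigcup_{\beta<\gamma}\dom(r_\beta)$. There are stationarily many regular $\gamma>\theta$ such that $\alpha_N<\gamma$ for all $N\in J_\gamma$. For these $\gamma$, the set $\dom(r_\gamma)\cap J_\gamma$ has size less than $\gamma$, so it is included in some $J_\beta$ with $\beta<\gamma$. On a stationary set we can fix $\beta$, and then fix $r_\gamma\res J_\beta$. The remaining $r_\gamma$ agree on their common domains. Two of the corresponding $p_\gamma$ are compatible, which gives two compatible conditions.

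For $\RR$, domains have size at most $\kappa$ and $\lambda$ is inaccessible, so the $\Delta$-system lemma gives the same conclusion.

(2) This follows from (1) and Easton's lemma.

(3) By Corollary \ref{cover}, no short sequences are added and $\theta=\mu^+$. By (1) and (2), $\kappa$ and $\lambda$ remain regular.

Given $\beta<\kappa$, choose $N_i\in K^-$ for $i<\theta$, with distinct values $\alpha_{N_i}>\beta$. Each condition omits some $N_i$ from its domain. So by density every ordinal below $\beta$ is the first place at which some $h_{N_i}$ takes the value $1$. Hence $\kappa=\theta^+$.

For $N\in L$ and $z\in N$, we can extend any condition by appending $c_z$ to its term at $N$. Thus each such $c_z$ occurs as a block of $h_N$, and $|N|$ is collapsed to $\kappa$. Hence $\lambda=\kappa^+$.

The functions $c_z\res\rho$ show that $2^\mu\ge\lambda$. Every subset of $\kappa$ has a name in $V_\lambda$, so $2^\kappa\le\lambda$.
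\end{proof}

We turn to the lifting of $j$.

\begin{lemma}\label{embed}
There is an isomorphism $e\in M$ from $\RR^*$ onto the complete suborder of $j(\RR^-)$ given by the subframe $(X,j(K^-)\cap P(X))$. It satisfies $e(s)=j(s)$ for all $s\in\RR^-$.
\end{lemma}
\begin{proof}
By Lemma \ref{trace}, $j\res V_\lambda$ is an isomorphism from $(V_\lambda,K)$ onto this subframe. Since $j$ fixes $\mu$ and $\theta$ and ${}^\lambda M\subseteq M$, the associated forcing is the same in $M$ and in $V$. So we obtain $e$ by moving each coordinate $z$ to $j(z)$, each index $N$ to $j[N]$, and, recursively, each term $\tau$ to $\{(x,e(s)):(x,s)\in\tau\}$.

For a condition in $\RR^-$, all the domains, indices and terms involved have size less than $\kappa$. So $j$ acts on them pointwise, and it agrees with $e$ by induction.
\end{proof}

The next lemma is a version of Kunen's master condition \cite{Ku}. The additional point is that each of its coordinates must be a name over the correct intermediate model.

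\begin{lemma}\label{master}
There is $m\in j(\UU(L))$ such that $(e(t),m)\le j(t)$ in $j(\RR)$ for every $t\in\RR$.
\end{lemma}
\begin{proof}
For $N'\in j(L)$, let $L(N')=\{N\in L:j[N]\subseteq N'\}$, an initial segment of $L$. We claim that $N'\in j(L(N'))$. This is clear if $L(N')=L$. Otherwise let $N_0$ be the least member of $L\setminus L(N')$. Then $j(N_0)\not\subseteq N'$, so $N'$ precedes $j(N_0)$ in $j(L)$, as claimed.

Work in $M$. The domain of $m$ is $\bigcup\{\dom(j(u)):u\in\UU(L)\}$. It is a subset of $j(L)$ of size $\lambda$, hence a strand. Let $N'$ belong to it. For $u\in\UU(L(N'))$, the indices of $e(1,u)$ are subsets of $N'$ with value $\kappa<\lambda=\alpha_{N'}$. So $e(1,u)\in\RR_{N'}$. Let $m(N')$ be an $\RR_{N'}$-name for
\[
\bigcup\{j(u)(N'):u\in\UU(L(N'))\text{ and }e(1,u)\text{ is in the generic filter}\}.
\]

We check that this is forced to be a sequence. Suppose a generic filter for $j(\RR^-)$ contains $e(1,u_0)$ and $e(1,u_1)$. Then it contains $e(s,u)$ for some $(s,u)\in\RR$ below $(1,u_0)$ and $(1,u_1)$. So it contains $e(s)=j(s)$, which forces that $j(u)(N')$ extends both $j(u_0)(N')$ and $j(u_1)(N')$. Thus the sequences in the union are comparable.

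The heights in each $u$ have a bound below $\kappa$, and this also bounds the heights in $j(u)$. So we may take $m(N')$ to be a term of height at most $\kappa$. Hence $m\in j(\UU(L))$.

Finally let $t=(s,u)\in\RR$. Then $e(t)\le e(s)=j(s)$. For $N'\in\dom(j(u))$, put $u'=u\res L(N')$. By the first paragraph, $j(u')(N')=j(u)(N')$. Since $e(t)\res N'\le e(1,u')$, this restriction forces $j(u)(N')\subseteq m(N')$.
\end{proof}

We fix the following notation for the rest of the paper. Let $G$ be $\RR$-generic over $V$, let $G_\PP$ be its restriction to $\PP$, and let
\[
\Sb=j(\RR^-)/e[G].
\]
The poset $j(\RR^-)$ is $\lambda$-c.c.\ in $M$, hence in $V$. So $\Sb$ is $\lambda$-c.c.\ in $V[G]$. Let $G'$ be $\Sb$-generic over $V[G]$. It is $j(\RR^-)$-generic over $V$, and $G^*=e^{-1}[G']\supseteq G$ is $\RR^*$-generic over $V$.

Let $U$ be $j(\UU(L))$-generic over $V[G']$, with $m\in U$. Then $G'\times U$ generates a $j(\RR)$-generic filter $G''$ over $M$. By Lemma \ref{master}, $j[G]\subseteq G''$, so $j$ lifts to
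\[
j:V[G]\to M[G''].
\]

\begin{lemma}\label{chang}
In $V[G]$, every structure on $\lambda$ in a countable language has an elementary substructure $S\supseteq\theta$ with $|S|=\kappa$ and $|S\cap\kappa|=\theta$.
\end{lemma}
\begin{proof}
Let $\mathfrak A$ be such a structure. The set $j[\lambda]\in M$ is an elementary substructure of $j(\mathfrak A)$. In $M[G'']$ it has size $j(\kappa)$, and its intersection with $j(\kappa)$ is $\kappa$, which has size $\theta$ there. Now apply elementarity.
\end{proof}

\begin{lemma}\label{sat}
In $V[G]$ there is a normal $\lambda$-saturated ideal on $\kappa$.
\end{lemma}
\begin{proof}
We follow \cite{Ku}. List the $\RR$-names in $V_\lambda$ for subsets of $\kappa$ as $\langle\dot A_i:i<\lambda\rangle$. The poset $j(\UU(L))$ is $\lambda$-closed in $V$. By Easton's lemma, there is in $V$ a $\le^*$-decreasing sequence $\langle m_i:i<\lambda\rangle$ below $m$ such that, for each $i$, there are densely many $s\in j(\RR^-)$ for which $(s,m_i)$ decides ``$\kappa\in j(\dot A_i)$'' over $M$. In $V[G']$ put
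\[
D=\{\dot A_i^G:(s,m_i)\Vdash\kappa\in j(\dot A_i)\text{ for some }s\in G'\}.
\]

Given $i^*<\lambda$, we may choose $U$ to contain $m_{i^*}$. For the resulting lift and any $i\le i^*$, the displayed requirement on $i$ is equivalent to $\kappa\in j(\dot A_i^G)$. So that requirement depends only on the set $\dot A_i^G$. Moreover, on any family in $V[G]$ of at most $\kappa$ subsets of $\kappa$, $D$ agrees with the ultrafilter derived from some lift of $j$. Hence $D$ is a nonprincipal ultrafilter on $P(\kappa)^{V[G]}$, which is $\kappa$-complete and normal for sequences in $V[G]$.

In $V[G]$, let $\mathcal I=\{A\subseteq\kappa:\ \Vdash_\Sb A\notin\dot D\}$. This is a proper, normal, $\kappa$-complete ideal containing the singletons. The Boolean values $\|A\in\dot D\|$ turn an antichain of $P(\kappa)/\mathcal I$ into an antichain in the completion of $\Sb$. So $\mathcal I$ is $\lambda$-saturated.
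\end{proof}

We have proved items (1)--(3) of Theorem \ref{main}.

\section{The Tree Property in $V^{\RR}$}

The lifted embedding provides a branch through any $\kappa$-tree of $V[G]$, and Theorem \ref{approx} will place this branch in $V[G^*]$. So we first study the passage from $V[G]$ to $V[G^*]$, which adds the coordinates in $E$. All of these coordinates have access to $c_\gamma$ for every $\gamma<\kappa$. This allows a splitting argument like those of Jensen and Schlechta \cite{JS} and Unger \cite{Un}. The poset $\QQ$ below is needed only in Section 6, and may be taken trivial until then.

\begin{lemma}\label{branch}
Let $\QQ$ be a $\theta$-c.c.\ poset of $V[G_\PP]$, and let $H$ be $\QQ$-generic over $V[G^*]$. If $T$ is a $\kappa$-tree in $V[G][H]$, then every cofinal branch of $T$ in $V[G^*][H]$ belongs to $V[G][H]$.
\end{lemma}
\begin{proof}
Choose a name for $\QQ$ so that $\BB=\PP*\dot\QQ$ is $\theta$-c.c. By Easton's lemma and Lemma \ref{terms}, $\QQ$ is $\theta$-c.c.\ in $V[G]$, so $\kappa$ is regular in $V[G][H]$.

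The triples $(a,r,v)$ with $a\in\BB$, $r\in\UU(K^-\cup L)$ and $v\in\UU(E)$ form a dense subset of $\RR^**\dot\QQ$. Dropping $v$ is an exact projection onto a dense subset of $\RR*\dot\QQ$. We may assume that the underlying set of $T$ is $\kappa$. Let $\dot T$ be an $\RR*\dot\QQ$-name for it. Suppose that $(\bar a,\bar r,\bar v)$ forces that $\dot T$ is such a tree, and that $\dot b$ is a cofinal branch of $\dot T$ outside $V[G][H]$.

\begin{claim}
Let $r\le^*\bar r$ and $v\le^*\bar v$. There are $r'\le^*r$, $v^0,v^1\le^*v$, and a maximal antichain $A$ below $\bar a$, such that for each $a\in A$ the conditions $(a,r',v^0)$ and $(a,r',v^1)$ disagree about some $\beta_a<\kappa$.
\end{claim}
\begin{proof}
We add elements to $A$ one at a time, while strengthening a triple $(r,v^0,v^1)$ in the order $\le^*$. We start with $(r,v,v)$ and take unions at limits.

Suppose $a\le\bar a$ is incompatible with all elements chosen so far. By Lemma \ref{split}, there are
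\[
(a',r',w^0),\ (a',r',w^1)\le(a,r,v^0)
\]
which disagree about some $\beta$. Extend $(a',r',v^1)$ to $(a'',r'',w)$ deciding whether $\beta\in\dot b$. For one value of $k$, the conditions $(a'',r'',w^k)$ and $(a'',r'',w)$ disagree about $\beta$. Put $a''$ into $A$, and continue with the triple
\[
(r''\triangleright r,\ w^k\triangleright v^0,\ w\triangleright v^1).
\]
By Lemma \ref{terms}(2), this preserves the new disagreement and all earlier ones. As $\BB$ is $\theta$-c.c., the construction ends in fewer than $\theta$ steps.
\end{proof}

Apply the claim $\rho$ times, using $\theta$-closure at limits. We obtain a single $r\le^*\bar r$ and conditions $v_\sigma$ for $\sigma\in{}^{<\rho}2$, with $v_\emptyset=\bar v$, which are $\le^*$-decreasing along branches. For each $\sigma$, the conclusion of the claim holds for $r,v_{\sigma^\frown0},v_{\sigma^\frown1}$, with an antichain $A_\sigma$ and ordinals $\beta_{\sigma,a}$. There are fewer than $\theta$ of these ordinals in all.

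For $\gamma<\kappa$, define $w_\gamma$ on $\bigcup_\sigma\dom(v_\sigma)$ by letting $w_\gamma(N)$ be a term for
\[
\bigcup\{v_\sigma(N):\sigma\subseteq c_\gamma\}.
\]
This is an $N$-term, since $\gamma\in N$ for all $N\in E$. As $\rho<\theta$, we have $w_\gamma\in\UU(E)$, and clearly $w_\gamma\le^*\bar v$.

Now work in an extension by $\RR*\dot\QQ$ whose generic filter contains $(\bar a,r)$. Fix a level of $T$ above all the nodes $\beta_{\sigma,a}$. For each $\gamma<\kappa$, the condition $(\bar a,r,w_\gamma)$ lies in the quotient forcing. Extend it there to decide the node $y_\gamma$ of $\dot b$ on the chosen level. Note that it forces $(a,r,v_\sigma)$ into the generic filter whenever $\sigma\subseteq c_\gamma$ and $a$ is in the generic filter on $\BB$.

Let $\gamma\ne\gamma'$, and let $\sigma\in V$ be the longest common initial segment of $c_\gamma\res\rho$ and $c_{\gamma'}\res\rho$. Take $a\in A_\sigma$ in the generic filter on $\BB$. Then $\beta_{\sigma,a}$ lies below exactly one of $y_\gamma$ and $y_{\gamma'}$. So the chosen level has $\kappa$ distinct nodes, a contradiction.
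\end{proof}

\begin{lemma}
$TP(\kappa)$ holds in $V[G]$.
\end{lemma}
\begin{proof}
Let $T\in V[G]$ be a $\kappa$-tree with underlying set $\kappa$. It has a name in $V_\lambda$, so $T\in M[G]$. The predecessors of a node on level $\kappa$ of $j(T)$ form a cofinal branch $b\in M[G'']$ of $T$. By Lemma \ref{card}(2) and elementarity, $b\in M[G']$.

If $x\in M$ has size less than $\theta$, then $x\cap T$ lies below some level of $T$. So $b\cap x$ is determined by a single node, and belongs to $M[G]\subseteq M[G^*]$. Apply Theorem \ref{approx} in $M$ to $j(\RR^-)$, with $Z_0=X$. By Lemma \ref{embed}, it gives $b\in M[G^*]\subseteq V[G^*]$. Lemma \ref{branch} now gives $b\in V[G]$.
\end{proof}

\begin{lemma}
$TP(\lambda)$ holds in $V[G]$.
\end{lemma}
\begin{proof}
Let $i:V\to M_1$ be the ultrapower by a normal measure on $\lambda$. A member of $i(K^-\cup L)$ which is included in $V_\lambda$ has its largest limit ordinal below $\lambda$, and so belongs to $K^-\cup L$. Thus $\RR$ is the suborder of $i(\RR)$ associated with $Z_0=V_\lambda$ in Theorem \ref{approx}.

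Since $i$ is the identity on $\RR$, we may extend $G$ to an $i(\RR)$-generic filter $G_1$ and lift $i$. Any $\lambda$-tree on $\lambda$ in $V[G]$ belongs to $M_1[G]$ and has a cofinal branch in $M_1[G_1]$. As in the previous proof, Theorem \ref{approx} puts this branch in $M_1[G]\subseteq V[G]$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Double Successors of Singular Cardinals}

As in \cite{GM}, we singularize $\mu$ by a forcing defined in the Cohen submodel. Following Honzik and Stejskalov\'a \cite{HS}, we use it after the collapse. The next proof uses systems of tree orders, as in \cite{MS,Ne}.

\begin{lemma}\label{centered}
Suppose that in $V[G_\PP]$ the poset $\QQ$ is the union of downward directed sets $Q_n$, for $n<\mu$. Then over $V[G]$ it forces $TP(\kappa)$, and it preserves the conclusions of Lemmas \ref{chang} and \ref{sat}.
\end{lemma}
\begin{proof}
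The hypothesis passes to the part of $\QQ$ below any condition. It also implies that $\QQ$ is $\theta$-c.c.\ in every extension preserving $\theta$.

\emph{The tree property.} Suppose that $\QQ$ forces $\dot T$ to be a $\kappa$-tree with no cofinal branch. We may assume that its level $\beta$ is a subset of $\{\beta\}\times\theta$ containing $(\beta,0)$. Put $x<_ny$ if some member of $Q_n$ forces $x<_{\dot T}y$. Call $B\subseteq\kappa\times\theta$ an \emph{$n$-branch} if it meets unboundedly many levels and, for $y\in B$ and $x$ on a lower level, $x\in B$ if and only if $x<_ny$. Distinct $n$-branches are disjoint from some level on.

Let $t=(\kappa,0)$, a node of $j(\dot T)$, and put
\[
b_n=\{x\in\kappa\times\theta:\text{some member of }j(Q_n)\text{ forces }x<t\}.
\]
The sequence of these sets is in $M[G']$, by Lemma \ref{card}(2). By directedness, each $b_n$ is either bounded or an $n$-branch. In the second case its bounded initial segments lie in $M[G]$, so $b_n\in M[G^*]$ by Theorem \ref{approx}.

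Apply Corollary \ref{cover} in $M$ to a sequence of $\RR^*$-names for the unbounded $b_n$. This gives a family $\mathcal B\in M[G^*]$ of size at most $\mu$ which contains all of them. By the same corollary, $\kappa$ has cofinality at least $\theta$ in $M[G']$. Choose $\beta^*<\kappa$ such that the bounded $b_n$ lie below level $\beta^*$, and such that for each $n$, distinct $n$-branches in $\mathcal B$ are disjoint from level $\beta^*$ on.

Fix $x$ on level $\beta^*$ and $q^*\in j(\QQ)$ forcing $x<t$. For $y$ on a higher level, let
\[
C_y=\{n<\mu:\text{some $n$-branch in $\mathcal B$ contains both $x$ and $y$}\}.
\]
The map $y\mapsto C_y$ is in $V[G^*]$. Each $C_y$ is in $V[G]$ by Corollary \ref{cover}, and $j(C_y)=C_y$. Say that $q\in\QQ$ is \emph{good for $y$} if $n\in C_y$ whenever $Q_n$ contains an extension of $q$.

Let $\beta^*<\beta<\kappa$. Some $q'\le q^*$ forces $y<t$ for some $y$ on level $\beta$. If $j(Q_n)$ contains an extension of $q'$, then $x,y\in b_n$, so $n\in C_y$. By elementarity, some $q\in\QQ$ is good for $y$. Hence in $V[G^*]$ we can choose, for each such $\beta$, a node $y_\beta$ on level $\beta$ and a condition $q_\beta$ good for it.

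Suppose $\beta<\gamma$ and $q\le q_\beta,q_\gamma$, with $q\in Q_n$. Then $n\in C_{y_\beta}\cap C_{y_\gamma}$. The two witnessing $n$-branches contain $x$, so they coincide, and $y_\beta<_ny_\gamma$. Thus $q$ is compatible with a condition forcing $y_\beta<_{\dot T}y_\gamma$. Since $q$ was arbitrary, every common extension of $q_\beta$ and $q_\gamma$ forces this.

In $V[G^*]$, $\QQ$ is $\theta$-c.c.\ and $\kappa$ has cofinality at least $\theta$. So some condition forces that unboundedly many $q_\beta$ lie in the generic filter $H$. Then $T$ has a cofinal branch in $V[G^*][H]$. By Lemma \ref{branch} it has one in $V[G][H]$, a contradiction.

\emph{Saturation.} This is a familiar argument; compare \cite{BT}. By the chain condition, the ideal $\mathcal I$ of Lemma \ref{sat} generates a normal ideal in the extension. Moreover, any name for a member of that ideal is forced to be covered by a fixed member of $\mathcal I$.

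Suppose $\langle\dot A_i:i<\lambda\rangle$ is forced to be an antichain of positive sets. Let $A_{i,n}$ be the set of $\beta$ which some member of $Q_n$ forces into $\dot A_i$. For each $i$, some $A_{i,n}$ is $\mathcal I$-positive. By saturation there are $n$ and $i\ne i'$ with $A_{i,n}\cap A_{i',n}\notin\mathcal I$. But some $B\in\mathcal I$ is forced to cover $\dot A_i\cap\dot A_{i'}$, and directedness gives $A_{i,n}\cap A_{i',n}\subseteq B$. This is a contradiction.

\emph{Chang's conjecture.} Given a name for a structure on $\lambda$, use the chain condition to choose $F:\mu\times\lambda^{<\omega}\to\lambda$ in $V[G]$ such that $F(\cdot,\vec\beta)$ lists all possible values of its Skolem functions at $\vec\beta$. A set $S$ as in Lemma \ref{chang} which is closed under $F$ is forced to be an elementary substructure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
By Laver's theorem \cite{La}, we may assume that $\mu$ remains supercompact after any $\mu$-directed closed forcing. The preparation has size $\mu$ and can be started above $\delta$, so it preserves the huge cardinal and the regularity of $\delta$. Now carry out the construction of Sections 3 and 4. Then $\mu$ is supercompact in $V[G_\PP]$.

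In that model, let $\QQ$ be Prikry forcing if $\delta=\omega$. Otherwise let it be Magidor forcing \cite{Ma78} for a Mitchell-increasing $\delta$-sequence of normal measures on $\mu$, with all points of the generic sequence above $\delta$. By Corollary \ref{cover}, $V[G]$ has the same subsets of $\mu$ as $V[G_\PP]$. So $\QQ$ is still Prikry or Magidor forcing in $V[G]$. It therefore preserves cardinals and makes $\mu$ a strong limit cardinal of cofinality $\delta$. It is $\theta$-c.c.\ and has size $\lambda$, so $2^\mu=\lambda$ persists.

Conditions with the same part below $\mu$ form a downward directed set, and there are $\mu$ such parts. Lemma \ref{centered} gives the remaining assertions.
\end{proof}

\end{document}
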